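\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cf}{\mathcal F}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\cg}{\mathcal G}
\newcommand{\vp}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\hH}{\widehat H}
\newcommand{\Cr}{\mathrm{Cr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\large\textbf{$K$-Theory and $q$-Brownian Chaos}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small\noindent{\bf Abstract:}
In 1982, Pimsner and Voiculescu \cite{PV82} answered a question of Kadison by showing that the reduced $C^*$-algebra of a free group contains no projection other than $0$ and $1$. The same holds for the $C^*$-algebra of the free Brownian motion, whose $K$-groups were computed by Voiculescu \cite{Vo}. For the $q$-Brownian motion, these facts were known for finitely many increments when $|q|$ is below a threshold depending on their number. We prove them for every $q\in(-1,1)$ and any number of increments: each $q$-Gaussian $C^*$-algebra is $KK$-equivalent to $\C$. In particular, the law of a self-adjoint finite sum of multiple $q$-integrals is always supported by an interval. The proof deforms the crossing weights of colored pairings, of the kind that appear in the Fourth Moment Theorem of Deya, Noreddine and Nourdin \cite{DNN}. It also covers mixed $q$-Gaussian, $q$-Araki--Woods and Yang--Baxter deformations.}

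\bigskip

\section{Introduction and main results}

Frisch and Bourret \cite{FB} proposed in 1970 to deform the Wick formula by charging a factor $q$ for every crossing. Two decades later, Bo\.zejko and Speicher \cite{BS91} realized the resulting moments by bounded operators for all $|q|<1$. The process so obtained, the $q$-Brownian motion, runs from the fermionic case $q=-1$, through the free case $q=0$, to the classical case $q=1$. The two ends differ sharply as far as supports are concerned. The law of a polynomial in classical Gaussian variables has connected support, whereas a fermionic variable takes only two values. This paper is about what happens in between.

\smallskip

Let us fix the setting. Let $\mathcal M$ be a von Neumann algebra with a faithful normal tracial state $\vp$. The \emph{law} of a self-adjoint $F\in\mathcal M$ is the probability measure with moments $\vp(F^r)$. Since $\vp$ is faithful, its support is the spectrum of $F$. We write $\mathcal P_2(r)$ for the set of pairings of $\{1,\ldots,r\}$, and $\Cr(\pi)$ for the number of couples $\{a,b\},\{c,d\}\in\pi$ with $a<c<b<d$.

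\begin{definition}
Fix $q\in(-1,1)$ and a separable real Hilbert space $K$ of dimension $d\in\{1,2,\ldots,\infty\}$. A \emph{$q$-Gaussian family} over $K$ is a linear map $X$ from $K$ to the self-adjoint part of $\mathcal M$ such that
\begin{equation}\label{wick}
\vp\big(X(h_1)\cdots X(h_r)\big)=\sum_{\pi\in\mathcal P_2(r)}q^{\Cr(\pi)}\prod_{\{a,b\}\in\pi}\langle h_a,h_b\rangle .
\end{equation}
The unital $C^*$-algebra that it generates depends only on $q$ and $d$. It is called the \emph{$q$-Gaussian $C^*$-algebra} and denoted by $A_q(d)$.
\end{definition}

The $q$-Brownian motion corresponds to $K=L^2(\R_+)$ and $X_t=X({\bf 1}_{[0,t]})$. Its multiple integrals $I_n(f)$, $f\in L^2(\R_+^n)$, were constructed by Donati-Martin \cite{DM}. They belong to $A_q(\infty)$, because the operator norm and the $L^2$-norm are equivalent on each chaos \cite{Bo99}.

\smallskip

A gap in the spectrum of a self-adjoint element of a $C^*$-algebra yields a non-trivial projection in that algebra, and conversely. Asking whether supports are connected is therefore the $q$-analogue of Kadison's question on free groups. The natural tool for it is $K$-theory. If the group $K_0$ is generated by the class of the unit, then every projection has an integer trace, and so equals $0$ or $1$. Here is what was known.

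\begin{theorem}[Pimsner, Voiculescu \cite{PV82}; Voiculescu \cite{Vo}]\label{t:free}
The algebra $A_0(d)$ has no projection other than $0$ and $1$. Moreover, $K_0(A_0(d))=\Z[1]$ and $K_1(A_0(d))=0$.
\end{theorem}

\begin{theorem}[Guionnet, Shlyakhtenko \cite{GS}]\label{t:GS}
For each finite $d$ there exists $q_0(d)>0$ such that $A_q(d)\cong A_0(d)$ whenever $|q|<q_0(d)$.
\end{theorem}

Theorem \ref{t:free} is also a case of Germain's work on reduced free products \cite{Ge}. Theorem \ref{t:GS} has been extended to other small deformations in \cite{Ne,NZ}. This route cannot lead to a general answer, since $A_q(\infty)$ is not isomorphic to $A_0(\infty)$ for any $q\neq0$ \cite{BCKW}. For all $|q|<1$, Kuzmin \cite{Ku} identified the algebra generated by the $q$-creation operators with a Cuntz--Toeplitz algebra. That algebra is much larger than $A_q(d)$ and contains many projections, so it does not decide the matter. Recent work on $A_q(d)$ and its relatives deals with simplicity \cite{AJW}, selflessness \cite{KLW} and matrix models \cite{CC}. To our knowledge, the existence of projections and the value of the $K$-groups have remained open for $d\geq2$ outside the range of Theorems \ref{t:free} and \ref{t:GS}. Our main result settles both questions.

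\begin{theorem}\label{t:main}
For every $q\in(-1,1)$ and every $d\in\{1,2,\ldots,\infty\}$, the unital inclusion $\C\to A_q(d)$ is a $KK$-equivalence. In particular:

\smallskip
\noindent(i) $K_0(A_q(d))=\Z[1]\cong\Z$ and $K_1(A_q(d))=0$.

\smallskip
\noindent(ii) The only projections in $A_q(d)$ are $0$ and $1$.
\end{theorem}

Our proof is reminiscent of the way in which Deya, Noreddine and Nourdin \cite{DNN} count crossings, namely bundle by bundle: $n$ parallel strands crossing $m$ others cost $q^{nm}$. In their Fourth Moment Theorem, integrals of different orders thus converge to a family whose Wick formula runs over \emph{colored} pairings, the weight of a crossing depending on the two colors that meet \cite[Theorem 3.1]{DNN}. Both features have analogues here.

First, we take two copies $X^0$ and $X^1$ of a $q$-Gaussian family, and we treat the weight of a bicolored crossing as a parameter. For $s\in[0,1]$, the factor $q^{\Cr(\pi)}$ in \eqref{wick} is replaced by
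\begin{equation}\label{colored}
q^{\Cr(\pi_0)}\,q^{\Cr(\pi_1)}\,(sq)^{\Cr(\pi_0,\pi_1)},
\end{equation}
where $\pi_\al$ is the set of pairs of color $\al$ and $\Cr(\pi_0,\pi_1)$ counts the crossings between $\pi_0$ and $\pi_1$. For $s=0$ the two copies are free. For $s=1$ they are jointly $q$-Gaussian, so that one can be rotated onto the other.

Second, we separate the strands that stay inside a block from those that pass through the whole of it. The latter pay at most $|q|^n$ for a block of length $n$. For finite $d$ this gives an exact formula
\begin{equation}\label{coupling-intro}
X^0(h)=Y^0(h)\ot1+Q\ot X(h),\qquad X^1(h)=Y^1(h)\ot1,
\end{equation}
in which $Q$ is a compact operator. Letting $s$ go from $0$ to $1$, and then rotating $X^0$ onto $X^1$, we deform the identity class of $A_q(d)$ into a class that factors through $\C$.

\smallskip

Several ingredients have a history. Rotation homotopies are classical in the $K$-theory of free products \cite{Cu,Ge}, and the rotation of $q$-Gaussian families was used by Avsec \cite{Av} for von Neumann algebras. The compactness of commutators between left and right operators is due to Shlyakhtenko \cite{Sh}. For one variable and one strand of the second color, \eqref{coupling-intro} is the three-term recurrence of the Al-Salam--Chihara polynomials (see \cite{BMS}). Related coproduct formulae occur in the physics of chord diagrams \cite{LS}.

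\smallskip

One may wonder $(a)$ whether the range of $q$ can be enlarged, and $(b)$ whether the particular form of \eqref{wick} matters. As for $(a)$, the theorem fails at $q=-1$, where $(1+X(h))/2$ is a projection of trace $1/2$ for any unit vector $h$. As for $(b)$, we shall deduce Theorem \ref{t:main} from a statement about Yang--Baxter deformations (Theorem \ref{t:general}), which does not even require a trace. We make no claim about the isomorphism problem for these algebras. Theorem \ref{t:main} only shows that $KK$-theory cannot tell them apart.

\smallskip

Let us return to supports. For scalar Wigner integrals ($q=0$), connectedness is recorded in \cite{Mai}. We obtain it for all $q$, in a matrix form.

\begin{theorem}[Gap labelling]\label{t:gaps}
Fix $q\in(-1,1)$ and $m\geq1$. Let $F$ be a self-adjoint $m\times m$ matrix whose entries are finite sums of multiple integrals with respect to a $q$-Brownian motion, and let $\mu$ be its law under $\frac1m\mathrm{Tr}\ot\vp$. Then the support of $\mu$ has at most $m$ connected components, and the mass of each is a multiple of $1/m$. For $m=1$, the support is a compact interval, possibly reduced to a point.
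\end{theorem}

Our last application concerns stationary sequences. No decay of the covariance is needed.

\begin{theorem}[Stationary $q$-Gaussian potentials]\label{t:stat}
Fix $q\in(-1,1)$ and let $\mathcal M$ act on a Hilbert space $\cg$. Let $G_l=X(e_l)$, $l\in\Z$, where the $e_l\in K$ are unit vectors and $\langle e_k,e_l\rangle$ depends only on $k-l$. For every continuous $f:\R\to\R$, the spectrum of the operator
\[
(\mathsf H\psi)(l)=\psi(l+1)+\psi(l-1)+f(G_l)\psi(l),\qquad\psi\in\ell^2(\Z;\cg),
\]
is an interval.
\end{theorem}

Section \ref{s:fock} sets up the two-colored Fock spaces and proves the general form of \eqref{coupling-intro}. Section \ref{s:proof} contains the homotopy and the proofs of Theorems \ref{t:main}, \ref{t:gaps} and \ref{t:stat}.

\section{Twisted Fock spaces and a coupling formula}\label{s:fock}

In this section $H$ is a complex Hilbert space of finite dimension $d$. Inner products are linear in the second variable, and $\langle g|$ is the functional $\langle g,\cdot\rangle$. We fix $\kappa\in(0,1)$.

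\subsection{Creation operators}

A \emph{twist} is a self-adjoint operator $T$ on $H\ot H$ such that $\|T\|\leq\kappa$ and $T_1T_2T_1=T_2T_1T_2$, where $T_k$ is $T$ acting on the factors $k$ and $k+1$ of a tensor power. The basic example is $T(g\ot h)=q\,h\ot g$. On $H^{\ot n}$, $n\geq1$, put
\begin{align*}
L_n&=1+T_1+T_1T_2+\cdots+T_1\cdots T_{n-1},\\
R_n&=1+T_{n-1}+T_{n-1}T_{n-2}+\cdots+T_{n-1}\cdots T_1 .
\end{align*}
Let $P_n=\sum_{\sigma\in\mathfrak S_n}T_\sigma$, where $T_\sigma$ is the product of the $T_k$ along a reduced word for $\sigma$, and let $P_0=1$. By Bo\.zejko and Speicher \cite{BS94}, $P_n$ is strictly positive and
\begin{equation}\label{factor}
P_n=(1\ot P_{n-1})L_n=(P_{n-1}\ot1)R_n .
\end{equation}
The Fock space $\cf=\cf_T$ is the orthogonal sum of $\C\Omega$ and of the spaces $H^{\ot n}$ with inner products $\langle u,P_nv\rangle$. We call $n$ the \emph{degree}. For $h\in H$, set
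\[
\ell(h)u=h\ot u,\qquad r(h)u=u\ot h,\qquad X(h)=\ell(h)+\ell(h)^* .
\]
The next lemma shows in particular that these operators are bounded. Its lower bound is due to Bo\.zejko \cite{Bo98} and rests on an identity of Zagier \cite{Za}. We include the proof because we need uniformity in $T$.

\begin{lemma}\label{l:bounds}
Let $c=\prod_{k\geq1}\frac{1-\kappa^k}{1+\kappa^k}>0$. The concatenation map $\mathsf m:\cf\ot H\to\cf$ has range $\Omega^\perp$ and satisfies
\[
c\,\|\zeta\|^2\leq\|\mathsf m\zeta\|^2\leq(1-\kappa)^{-1}\|\zeta\|^2 .
\]
The same holds for the concatenation map $H\ot\cf\to\cf$.
\end{lemma}

\begin{proof}
Reversing the order of the tensor factors turns a twist into a twist, so it suffices to treat $H\ot\cf$. By \eqref{factor}, $L_n$ is positive for the inner product defined by $1\ot P_{n-1}$, and we must show that its eigenvalues lie in $[c,(1-\kappa)^{-1}]$. To do so we may use the undeformed operator norm. Clearly $\|L_n\|\leq(1-\kappa)^{-1}$.

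For $n\geq2$, let $\gamma=T_1\cdots T_{n-1}$. The braid relation gives $\gamma T_k=T_{k+1}\gamma$ for $k\leq n-2$. Since
\[
L_n=1+T_1(1\ot L_{n-1})=(L_{n-1}\ot1)+\gamma,
\]
we get $L_n\gamma=\gamma+T_1\gamma(L_{n-1}\ot1)$, and then $L_n(1-\gamma)=(1-T_1\gamma)(L_{n-1}\ot1)$. Hence
\[
\|L_n^{-1}\|\leq\frac{1+\kappa^{n-1}}{1-\kappa^n}\,\|L_{n-1}^{-1}\|,
\]
and $\|L_n^{-1}\|\leq1/c$ by induction. The range is thus closed, and it contains every $H^{\ot n}$ with $n\geq1$.
\end{proof}

By \eqref{factor}, on $H^{\ot n}$ we have
\begin{equation}\label{adjoints}
\ell(g)^*=(\langle g|\ot1)L_n,\qquad r(g)^*=(1\ot\langle g|)R_n .
\end{equation}
Let $(e_a)$ be an orthonormal basis of $H$. From $L_{n+1}=1+T_1(1\ot L_n)$ and $R_{n+1}=1+T_n(R_n\ot1)$ we obtain
\begin{align}
\ell(g)^*\ell(h)&=\langle g,h\rangle+\sum_{a,b}\langle g\ot e_a,T(h\ot e_b)\rangle\,\ell(e_a)\ell(e_b)^*,\label{left}\\
r(g)^*r(h)&=\langle g,h\rangle+\sum_{a,b}\langle e_a\ot g,T(e_b\ot h)\rangle\,r(e_a)r(e_b)^*.\label{right}
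\end{align}
We shall use the standard uniqueness of the Fock representation in the following form.

\begin{lemma}\label{l:wold}
Let $\cg=\bigoplus_{n\geq0}\cg_n$ be a graded Hilbert space. Let $\tilde r(h)$, depending linearly on $h\in H$, be bounded operators on $\cg$ that raise the degree by one and satisfy \eqref{right}. Put $\ck=\bigcap_h\ker\tilde r(h)^*$. Then
\[
U(k\ot v_1\ot\cdots\ot v_n)=\tilde r(v_n)\cdots\tilde r(v_1)k
\]
defines a unitary $U:\ck\ot\cf\to\cg$, and $U^*\tilde r(h)U=1\ot r(h)$. Likewise, operators $\tilde\ell(h)$ of the same kind satisfying \eqref{left} are unitarily equivalent to a multiple of the $\ell(h)$.
\end{lemma}

\begin{proof}
In $\langle U(k\ot v),U(k'\ot w)\rangle$, use \eqref{right} to move every $\tilde r^{\,*}$ to the right of every $\tilde r$. Each non-constant word obtained either ends with some $\tilde r^{\,*}$, which kills $k'$, or begins with some $\tilde r$, whose range is orthogonal to $k$. What remains is $\langle k,k'\rangle$ times a scalar depending only on $v$, $w$ and $T$. The same computation in $\cf$, with $k=k'=\Omega$, identifies this scalar as $\langle v,w\rangle_\cf$. So $U$ is isometric.

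The orthogonal complement of $\ck\cap\cg_n$ in $\cg_n$ is the closed span of the spaces $\tilde r(h)\cg_{n-1}$. By induction on $n$, the range of $U$ contains every $\cg_n$. The left case is symmetric.
\end{proof}

\begin{definition}\label{d:sym}
Let $h_1,\ldots,h_d$ be a basis of $H$, not necessarily orthonormal. Define operators $b_{ij}$ on $H$ by
\[
T(h_i\ot v)=\sum_j b_{ij}v\ot h_j,\qquad v\in H.
\]
We call $T$ \emph{crossing symmetric} in this basis if every $b_{ij}$ is self-adjoint. In that case we write $X_i=X(h_i)$ and $A_T=C^*(1,X_1,\ldots,X_d)\subset B(\cf)$.
\end{definition}

For an orthonormal basis, this is the condition of \cite{BS94} under which the vacuum state is a faithful trace. The terminology comes from \cite{CL}. In the basic example $b_{ij}=q\delta_{ij}1$, whatever the basis. From now on, $T$ is crossing symmetric in a fixed basis $(h_i)$.

\subsection{Two colors}

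Let $\ep_0,\ep_1$ be the standard basis of $\C^2$. Put $\hH=H\ot\C^2=H^0\oplus H^1$, and write $h^\al=h\ot\ep_\al$. For $s\in[0,1]$, define $S_s$ on $\C^2\ot\C^2$ by
\[
S_s(\ep_\al\ot\ep_\beta)=w_{\al\beta}\,\ep_\beta\ot\ep_\al,\qquad w_{00}=w_{11}=1,\quad w_{01}=w_{10}=s .
\]
This operator is self-adjoint, has norm one and satisfies the braid relation. So $T^{(s)}=T\ot S_s$ is a twist on $\hH\ot\hH\cong(H\ot H)\ot(\C^2\ot\C^2)$, with the same bound $\kappa$. Denote its Fock space by $\cf_s$. On $\cf_s$, the symbols $T_k,R_n,P_n,\mathsf m,\ell,r,X$ refer to $T^{(s)}$. In the basic example, the vacuum moments on $\cf_s$ are governed by the weights \eqref{colored}.

\smallskip

Our homotopy runs along the arc
\[
Z=\{(s,0):0\leq s\leq1\}\cup\{(1,\theta):0\leq\theta\leq\pi/2\}.
\]

\begin{lemma}\label{l:rep}
Fix $z=(s,\theta)\in Z$ and let $\ep=\cos\theta\,\ep_0+\sin\theta\,\ep_1$. The operators $\ell(h\ot\ep)$ and $r(h\ot\ep)$ on $\cf_s$ satisfy the relations \eqref{left} and \eqref{right} of the twist $T$. Consequently, there is a unital $*$-homomorphism $\lambda_z:A_T\to B(\cf_s)$ such that
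\[
\lambda_z(X_i)=\cos\theta\,X(h_i^0)+\sin\theta\,X(h_i^1).
\]
\end{lemma}

\begin{proof}
Complete $\ep$ to an orthonormal basis of $\C^2$, and let $\eta,\eta'$ range over this basis. Since either $\ep=\ep_0$ or $S_s$ is the flip, the numbers $\langle\ep\ot\eta,S_s(\ep\ot\eta')\rangle$ and $\langle\eta\ot\ep,S_s(\eta'\ot\ep)\rangle$ equal $1$ if $\eta=\eta'=\ep$, and $0$ otherwise. The relations of $T^{(s)}$, written in the basis $(e_a\ot\eta)$, therefore reduce to those of $T$. The left case of Lemma \ref{l:wold} now gives $\lambda_z$.
\end{proof}

Set
\[
\ck_s=\bigcap_{h\in H}\ker r(h^0)^*=\big(\mathsf m(\cf_s\ot H^0)\big)^\perp ,
\]
and let $\Pi$ be the orthogonal projection of $\cf_s$ onto $\ck_s$. This subspace is graded and contains $\Omega$. By \eqref{adjoints}, its part of degree $n\geq1$ is
\begin{equation}\label{Kn}
\ck_{s,n}=R_n^{-1}\big(\hH^{\ot(n-1)}\ot H^1\big).
\end{equation}
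By Lemmas \ref{l:wold} and \ref{l:rep}, appending a word of color $0$ defines a unitary
\[
U:\ck_s\ot\cf\to\cf_s,\qquad U(k\ot v_1\ot\cdots\ot v_n)=k\ot v_1^0\ot\cdots\ot v_n^0 .
\]
Note that $U^*\Pi U=1\ot p_\Omega$, where $p_\Omega$ is the projection onto the vacuum.

\subsection{Crossing a bundle}

A family of operators between graded spaces, indexed by $s$, will be called \emph{small} if it changes the degree by at most one and if its restriction to degree $n$ has norm at most $C\kappa^n$, with $C$ independent of $n$ and $s$.

\smallskip

Let $b_{ij}^\al=b_{ij}\ot\mathrm{diag}(w_{\al0},w_{\al1})$, which is a self-adjoint, color-preserving operator on $\hH$. Then $T^{(s)}(h_i^\al\ot v)=\sum_jb_{ij}^\al v\ot h_j^\al$ for $v\in\hH$. Hence a strand passes through a bundle $u\in\hH^{\ot n}$ according to the rule
\begin{equation}\label{pass}
T_n\cdots T_1(h_i^\al\ot u)=\sum_jQ_{ij}^\al u\ot h_j^\al,
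\end{equation}
where $Q^\al_{ij}\Omega=\delta_{ij}\Omega$ and, in degree $n\geq1$,
\begin{equation}\label{Q}
Q_{ij}^\al=\sum_{j_1,\ldots,j_{n-1}}b^\al_{ij_1}\ot b^\al_{j_1j_2}\ot\cdots\ot b^\al_{j_{n-1}j}.
\end{equation}
In the basic example, $Q^0_{ij}$ multiplies a word with $n_0$ letters of color $0$ and $n_1$ letters of color $1$ by $\delta_{ij}q^{n_0}(sq)^{n_1}$.

\begin{lemma}\label{l:Q}
The operators $Q_{ij}^\al$ on $\cf_s$ are self-adjoint and small, and they leave $\ck_s$ invariant. Moreover, for every $g\in\hH$,
\begin{equation}\label{comm}
[r(g)^*,\ell(h_i^\al)]=\sum_j\langle g,h_j^\al\rangle Q_{ij}^\al,\qquad
[X(h_i^\al),r(g)]=\sum_j\langle h_j^\al,g\rangle Q_{ij}^\al .
\end{equation}
\end{lemma}

\begin{proof}
For the undeformed inner product on $\hH^{\ot n}$, the operator $Q_{ij}^\al$ is self-adjoint by \eqref{Q}. By \eqref{pass} its norm is at most $C\kappa^n$, where $C$ depends only on the basis $(h_i)$. The braid relation gives $(T_n\cdots T_1)T_{k+1}=T_k(T_n\cdots T_1)$ for $k\leq n-1$. In view of \eqref{pass}, $Q_{ij}^\al$ then commutes with each $T_k$, hence with $P_n$ and $R_n$. So it is also self-adjoint for the inner product of $\cf_s$, with the same norm. It preserves $\hH^{\ot(n-1)}\ot H^1$ by \eqref{Q}, and therefore $\ck_{s,n}$ by \eqref{Kn}.

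Next, $R_{n+1}=1\ot R_n+T_n\cdots T_1$ for $n\geq1$. Together with \eqref{adjoints} and \eqref{pass}, this gives the first identity in \eqref{comm} in degrees $n\geq1$. It is immediate on $\Omega$. The second identity follows by taking adjoints, because $\ell(h_i^\al)$ commutes with $r(g)$.
\end{proof}

\subsection{The coupling formula}

Let $Y_i^\al=\Pi X(h_i^\al)|_{\ck_s}$, which is a self-adjoint operator on $\ck_s$. We can now prove the general form of \eqref{coupling-intro}.

\begin{theorem}\label{t:coupling}
On $\ck_s\ot\cf$, we have
\begin{equation}\label{coupling}
U^*X(h_i^0)U=Y_i^0\ot1+\sum_jQ_{ij}^0\ot X_j,\qquad U^*X(h_i^1)U=Y_i^1\ot1 .
\end{equation}
\end{theorem}

\begin{proof}
Put $y_i^\al=\Pi\ell(h_i^\al)|_{\ck_s}$, and let $k\in\ck_s$ and $g\in H^0$. By \eqref{comm},
\[
r(g)^*(h_i^0\ot k)=\sum_j\langle g,h_j^0\rangle Q_{ij}^0k,\qquad r(g)^*(h_i^1\ot k)=0 .
\]
On the other hand $Q_{ij}^0k\in\ck_s$, so Lemma \ref{l:rep} and \eqref{right} give
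\[
r(g)^*(Q_{ij}^0k\ot h_j^0)=\langle g,h_j^0\rangle Q_{ij}^0k .
\]
Thus $h_i^1\ot k$ and $h_i^0\ot k-\sum_jQ_{ij}^0k\ot h_j^0$ belong to $\ck_s$. The subtracted sum is orthogonal to $\ck_s$, and so
\[
h_i^0\ot k=y_i^0k+\sum_jQ_{ij}^0k\ot h_j^0,\qquad h_i^1\ot k=y_i^1k .
\]
Appending an arbitrary word of color $0$ on the right, we find
\[
U^*\ell(h_i^0)U=y_i^0\ot1+\sum_jQ_{ij}^0\ot\ell(h_j),\qquad U^*\ell(h_i^1)U=y_i^1\ot1 .
\]
Adding the adjoints yields \eqref{coupling}, since each $Q_{ij}^0$ is self-adjoint.
\end{proof}

The operators $Y_i^0$ need not define a representation of $A_T$. We now show that, up to small errors, they are similar to operators that do. Let $\cl_s=\cf_s\ot H^1$, graded so that $u\ot g$ has degree $\deg u+1$, and define
\[
W:\cl_s\to\ck_s,\qquad W(u\ot g)=\Pi\,r(g)u .
\]

\begin{proposition}\label{p:W}
The operator $W$ preserves the degree, has range $\ck_s\ominus\C\Omega$, and satisfies $c\leq W^*W\leq(1-\kappa)^{-1}$. Moreover, each operator
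\[
Y_i^\al W-W\big(X(h_i^\al)\ot1\big)
\]
is small.
\end{proposition}

\begin{proof}
For $\zeta\in\cl_s$, we have
\[
\|W\zeta\|=\inf\big\{\|\mathsf m(\zeta-\eta)\|:\eta\in\cf_s\ot H^0\big\}.
\]
Since $\zeta\perp\eta$, the two bounds follow from Lemma \ref{l:bounds}. As $\Pi\mathsf m$ vanishes on $\cf_s\ot H^0$, the range of $W$ is $\Pi(\Omega^\perp)=\ck_s\ominus\C\Omega$.

Writing $X=X(h_i^\al)$, we have
\[
\big(Y_i^\al W-W(X\ot1)\big)(u\ot g)=\Pi\,[X,\Pi]\,r(g)u+\Pi\,[X,r(g)]\,u .
\]
The commutator $[X,r(g)]$ is small by Lemma \ref{l:Q}. By \eqref{coupling}, the operator $U^*[X,\Pi]U$ is zero if $\al=1$, and equals $\sum_jQ_{ij}^0\ot[X_j,p_\Omega]$ if $\al=0$. In total degree $n$, this sum only involves $Q_{ij}^0$ in degrees $n$ and $n-1$, so it is small too. Letting $g$ run over an orthonormal basis of $H^1$ finishes the proof.
\end{proof}

\section{$KK$-equivalence and applications}\label{s:proof}

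\subsection{Kasparov cycles}

We need only the basic facts of Kasparov's theory, see \cite[\S\S13, 17, 18]{Bl}. Let $A$ and $B$ be unital separable $C^*$-algebras. A \emph{cycle} consists of countably generated Hilbert $B$-modules $E^\pm$, unital representations $\pi^\pm$ of $A$ by adjointable operators on them, and an adjointable $V:E^-\to E^+$, such that
\begin{equation}\label{cycle}
V^*V-1,\qquad VV^*-1,\qquad\pi^+(a)V-V\pi^-(a)\quad(a\in A)
\end{equation}
are compact in the sense of Hilbert modules. A cycle has a class in $KK(A,B)$. This class is additive under direct sums, and it is zero if all the operators in \eqref{cycle} vanish. The identity $1_A\in KK(A,A)$ is the class of $E^+=A$ with left multiplication and $E^-=0$. For $A=B=\C$, the class is the Fredholm index of $V^*$. Finally, all the fibers of a cycle over $C([0,1],B)$ have the same class in $KK(A,B)$.

\smallskip

Let $\iota:\C\to A$ be the unital inclusion and let $\mathbf a\in KK(A,\C)$. The class $\iota_*\mathbf a\in KK(A,A)$ is obtained by tensoring a cycle for $\mathbf a$ with $A$. The class $\iota^*\mathbf a\in KK(\C,\C)$ is obtained by restricting the representations to the scalars. The map $\iota$ is a \emph{$KK$-equivalence} if some $\mathbf a$ satisfies $\iota_*\mathbf a=1_A$ and $\iota^*\mathbf a=1$. It then induces isomorphisms on $K_0$ and $K_1$.

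\smallskip

Here is the general form of our result.

\begin{theorem}\label{t:general}
Let $H$ be finite-dimensional. Let $T$ be a self-adjoint operator on $H\ot H$ with $\|T\|<1$, which satisfies the braid relation and is crossing symmetric in a basis $(h_i)$. Then $\iota:\C\to A_T$ is a $KK$-equivalence.
\end{theorem}

We first derive the three theorems of the introduction from it.

\bigskip

{\it Proof of Theorem \ref{t:main}}. For finite $d$, take $H=\C^d$ with its standard basis and $T(g\ot h)=q\,h\ot g$. The vacuum state is a faithful trace on $A_T$ with moments \eqref{wick}, see \cite{BS94,BKS}. So $A_T\cong A_q(d)$, and Theorem \ref{t:general} applies.

The algebra $A=A_q(\infty)$ is the closure of the increasing union of the algebras $A_m=A_q(m)$. Second quantization \cite{BKS} provides conditional expectations $A\to A_m$, and these converge pointwise to the identity. By \cite[Section 2.4]{MN}, the existence of such completely positive contractions yields, for every separable $D$, an exact sequence
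\[
0\to{\varprojlim}^1KK^1(A_m,D)\to KK(A,D)\to\varprojlim KK(A_m,D)\to0 .
\]
By the finite case, restriction to $\C$ identifies both inverse systems with constant ones. Hence $\iota^*:KK(A,D)\to KK(\C,D)$ is bijective for all $D$, and $\iota$ is a $KK$-equivalence by Yoneda's lemma.

Assertion $(i)$ follows. (For $d=\infty$ it also follows directly from the continuity of $K$-theory.) The trace $\vp$ induces a homomorphism $K_0(A_q(d))\to\R$ that sends $[1]$ to $1$. Therefore
\begin{equation}\label{integer}
(\mathrm{Tr}\ot\vp)(p)\in\Z\quad\text{for every projection }p\in M_m(A_q(d)).
\end{equation}
With $m=1$, the faithfulness of $\vp$ gives $(ii)$.\qed

\bigskip

{\it Proof of Theorem \ref{t:gaps}}. We have $F\in M_m(A_q(\infty))$, and the support of $\mu$ is the spectrum of $F$. If $S$ is a non-empty subset of the spectrum that is both closed and relatively open, then ${\bf 1}_S(F)$ is a non-zero projection in $M_m(A_q(\infty))$. By \eqref{integer}, $m\,\mu(S)$ is a positive integer. So there cannot be more than $m$ disjoint sets of this kind. A partition of the spectrum into the largest possible number of them consists of its connected components.\qed

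\bigskip

{\it Proof of Theorem \ref{t:stat}}. The $G_l$ generate a unital $C^*$-algebra $A\cong A_q(d)$, where $d$ is the dimension of the closed span of the $e_l$. By stationarity and faithfulness, $A$ has a trace-preserving automorphism $\beta$ with $\beta(G_l)=G_{l+1}$. The shift and the diagonal operators $(\beta^l(a))_{l\in\Z}$, $a\in A$, generate the reduced crossed product $A\rtimes_\beta\Z$. This algebra contains $\mathsf H$ and carries a faithful tracial state.

The Pimsner--Voiculescu sequence \cite{PV80} contains the exact piece
\[
K_0(A)\to K_0(A\rtimes_\beta\Z)\to K_1(A),
\]
where the first arrow is induced by the inclusion. By Theorem \ref{t:main}, $K_0(A\rtimes_\beta\Z)$ is thus generated by $[1]$. As above, the crossed product has no non-trivial projection, so the spectrum of $\mathsf H$ is connected.\qed

\subsection{The homotopy}

It remains to prove the general statement.

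\medskip

{\it Proof of Theorem \ref{t:general}}. Choose $\kappa\in(0,1)$ with $\|T\|\leq\kappa$, and write $A=A_T$. We shall build a cycle over $C(Z,A)$, and compute its fibers at the two ends $(0,0)$ and $(1,\pi/2)$ of the arc $Z$.

\bigskip

\fbox{Step 1: trivializing the spaces}\quad
In each degree, $\ck_s$ and $\cl_s$ have a finite dimension that does not depend on $s$. Their inner products depend continuously on $s$, and so does the subspace $\ck_{s,n}$, by \eqref{Kn}. The Gram--Schmidt procedure therefore provides, degree by degree, orthonormal bases that depend continuously on $s$. In degree zero we take $\Omega$. Through these bases we identify $\ck_s$ and $\cl_s$ with fixed graded Hilbert spaces $\ck$ and $\cl$. For $z=(s,\theta)\in Z$, put
\[
Y_i(z)=\cos\theta\,Y_i^0+\sin\theta\,Y_i^1\in B(\ck),\qquad B_i(z)=\lambda_z(X_i)\ot1\in B(\cl).
\]

The families $Y_i$, $B_i$, $Q_{ij}^0|_{\ck}$ and $W$ are uniformly bounded, by Lemmas \ref{l:bounds} and \ref{l:Q}. They change the degree by at most one, and their matrix entries are continuous in $z$. So they are $*$-strongly continuous, and they define adjointable operators on or between the Hilbert modules $\ck\ot C(Z)$ and $\cl\ot C(Z)$.

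A small family with continuous matrix entries is the uniform limit of its truncations to finitely many degrees. It is thus a compact operator of Hilbert $C(Z)$-modules. By Lemma \ref{l:Q} and Proposition \ref{p:W}, this applies to $Q_{ij}^0|_{\ck}$ and to $Y_iW-WB_i$.

\bigskip

\fbox{Step 2: the Fredholm operator}\quad
Since $W^*W\geq c$, we may define the adjointable operator $V=W(W^*W)^{-1/2}$. By Proposition \ref{p:W},
\begin{equation}\label{V}
V^*V=1,\qquad VV^*=1-p_\Omega .
\end{equation}
Write $\equiv$ for equality modulo compact operators of Hilbert $C(Z)$-modules. We have $Y_iW\equiv WB_i$. Since $Y_i$ and $B_i$ are self-adjoint, also $W^*Y_i\equiv B_iW^*$. Consequently
\[
W^*WB_i\equiv W^*Y_iW\equiv B_iW^*W .
\]
By continuous functional calculus, $(W^*W)^{-1/2}$ commutes with $B_i$ modulo compact operators as well. We conclude that
\begin{equation}\label{YV}
Y_iV\equiv VB_i .
\end{equation}

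\bigskip

\fbox{Step 3: the cycle}\quad
On $E^+=\ck\ot C(Z,A)$ and $E^-=\cl\ot C(Z,A)$, consider the self-adjoint adjointable operators
\begin{equation}\label{pi}
\pi^+(X_i)=Y_i\ot1+\cos\theta\sum_jQ_{ij}^0\ot X_j,\qquad\pi^-(X_i)=B_i\ot1 .
\end{equation}
We claim that they extend to representations of $A$. The fiber of $\pi^+(X_i)$ at $z$ lies in $B(\ck)\ot_{\min}A$. This algebra acts faithfully both on the module $\ck\ot A$ and on the Hilbert space $\ck\ot\cf$. On the latter, Theorem \ref{t:coupling} says that the fiber is $U^*\lambda_z(X_i)U$. The norm of an adjointable operator on $E^+$ is the supremum of the norms of its fibers. So for every non-commutative polynomial $p$,
\begin{align*}
\big\|p\big(\pi^+(X_1),\ldots,\pi^+(X_d)\big)\big\|&=\sup_{z\in Z}\big\|\lambda_z\big(p(X_1,\ldots,X_d)\big)\big\|\\
&\leq\|p(X_1,\ldots,X_d)\| ,
\end{align*}
by Lemma \ref{l:rep}. The same bound holds for $\pi^-$, whose fibers are amplifications of $\lambda_z$. This proves the claim.

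Now
\[
\pi^+(X_i)(V\ot1)-(V\ot1)\pi^-(X_i)=(Y_iV-VB_i)\ot1+\cos\theta\sum_jQ_{ij}^0V\ot X_j .
\]
The right-hand side is compact, by \eqref{YV} and Step 1. The elements $a$ for which $\pi^+(a)(V\ot1)-(V\ot1)\pi^-(a)$ is compact form a closed unital subalgebra of $A$. It contains the self-adjoint generators $X_i$, so it equals $A$. Together with \eqref{V}, this shows that $(E^\pm,\pi^\pm,V\ot1)$ is a cycle. As $Z$ is an arc, all its fibers have the same class $\mathbf x\in KK(A,A)$.

\bigskip

\fbox{Step 4: the fiber at $(0,0)$}\quad
When $s=0$, the twist $T^{(s)}$ kills $H^0\ot H^1$ and $H^1\ot H^0$, and preserves $H^0\ot H^0$ and $H^1\ot H^1$. So $R_n$ preserves each sequence of colors, and \eqref{Kn} becomes
\[
\ck_{0,n}=\hH^{\ot(n-1)}\ot H^1,\qquad n\geq1 .
\]
Since $b_{ij}^0$ now vanishes on $H^1$, formula \eqref{Q} gives $Q_{ij}^0=\delta_{ij}p_\Omega$ on $\ck_0$. Also $Y_i^0\Omega=\Pi h_i^0=0$. Hence $\pi^+(X_i)$ is left multiplication by $X_i$ on the summand $\Omega\ot A$, and equals $Y_i^0\ot1$ on its complement.

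Furthermore, $W(u\ot g)=r(g)u$ for $g\in H^1$, and $r(g)$ commutes with $X(h_i^0)$ by \eqref{comm}. Thus $Y_i^0W=WB_i$ exactly. The argument of Step 2 then holds with equalities, and gives $Y_i^0V=VB_i$. Therefore $V\ot1$ is a unitary from $\cl\ot A$ onto $(\ck\ominus\C\Omega)\ot A$ that intertwines the two representations. This part of the cycle has class zero, and what is left is the identity cycle. So $\mathbf x=1_A$.

\bigskip

\fbox{Step 5: the fiber at $(1,\pi/2)$}\quad
Here $\cos\theta=0$. By \eqref{pi}, the two representations have the form $\sigma^\pm\ot1$, where $\sigma^+$ and $\sigma^-$ are representations of $A$ on the Hilbert spaces $\ck$ and $\cl$, with $\sigma^+(X_i)=Y_i^1$ and $\sigma^-(X_i)=B_i$. By \eqref{V} and \eqref{YV}, the data $(\ck,\cl,\sigma^\pm,V)$ form a cycle. Let $\mathbf a\in KK(A,\C)$ be its class. Then $\mathbf x=\iota_*\mathbf a$, so Step 4 gives $\iota_*\mathbf a=1_A$. Finally, $\iota^*\mathbf a$ is the index of $V^*$, which equals $1$ by \eqref{V}. Hence $\iota$ is a $KK$-equivalence.\qed

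\begin{remark}
Besides the basic example, Theorem \ref{t:general} covers two familiar families.

\smallskip
\noindent
1. \emph{Mixed $q$-Gaussian algebras.} Here $(e_i)$ is orthonormal and $T(e_i\ot e_j)=q_{ij}\,e_j\ot e_i$, with $q_{ij}=q_{ji}\in(-1,1)$. The operators $b_{ij}=\delta_{ij}\,\mathrm{diag}(q_{i1},\ldots,q_{id})$ are self-adjoint. This family includes the limits in \cite[Theorem 3.1]{DNN}, for which the weights are $q^{N_iN_j}$. The vacuum state is a faithful trace, so these algebras have no non-trivial projection either. The same is true of any twist that is crossing symmetric in an orthonormal basis.

\smallskip
\noindent
2. \emph{$q$-Araki--Woods $C^*$-algebras} \cite{Hi}. Here $T$ is $q$ times the flip, and the generators are the $X(h)$ for $h$ in a real subspace $K$ with $K\cap iK=\{0\}$. When $K$ is finite-dimensional, a real basis of $K$ is a complex basis of $H=K+iK$, and $T$ is crossing symmetric in it. The vacuum state is not a trace in general, and we draw no conclusion about projections.

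\smallskip
\noindent
In both families one may allow infinitely many generators. Lemma \ref{l:wold} identifies the subalgebra generated by finitely many of them with some $A_T$. By continuity of $K$-theory, we again get $K_0=\Z[1]$ and $K_1=0$.
\end{remark}

\end{document}
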